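# Regularity of anisotropic minimal discs in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every elliptic parametric integrand on $\mathbb R^3$, we prove that every conformal solution of the disc-type Plateau problem is an immersion in the interior. It is $C^{1,\alpha}$ up to the boundary if the contour is $C^2$. We also prove that all nonconstant continuous conformal critical points are branched immersions. The integrand need not be even or close to the area, and it need not have a perfect dominance function. The proof starts from a version of the normal stabilisation that Bao and Li introduced for finite element schemes.

## 1. Introduction

An *elliptic integrand* is a continuous function $F(x,z)$ on $\mathbb R^3\times\mathbb R^3$ that is positively $1$-homogeneous in $z$, is positive and $C^2$ for $z\ne0$, and has $F_{zz}(x,z)$ positive definite on $z^\perp$. For a map $X$ of $w=u+iv$, the associated Cartan functional is
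$$\mathcal F(X)=\int F(X,X_u\times X_v)\,du\,dv .$$
We call $X$ *conformal* if $|X_u|=|X_v|$ and $X_u\cdot X_v=0$ a.e. A *conformal critical point* is a conformal $X\in C^0\cap W^{1,2}_{\rm loc}(\Omega,\mathbb R^3)$ whose first variation vanishes in all directions $\varphi\in C_c^\infty$.

Let $\Gamma$ be an oriented Jordan curve and $\mathbb D$ the unit disc. Let $\mathcal C(\Gamma)$ consist of the maps in $W^{1,2}(\mathbb D)\cap C^0(\overline{\mathbb D})$ whose boundary values are weakly monotone, positively oriented parametrisations of $\Gamma$. A *conformal minimiser* is a conformal map minimising $\mathcal F$ in $\mathcal C(\Gamma)$.

### Previous results

For the area, conformal minimisers are harmonic. Osserman, Gulliver and Alt [O, G, A] proved that they have no interior branch points.

For general $F$ the problem goes back to Morrey [M, Ch. 9]. Hildebrandt and von der Mosel [HM1, HM2] proved that conformal minimisers exist if $\Gamma$ is rectifiable and $m_1|z|\le F\le m_2|z|$. These minimisers are locally Hölder continuous and in $W^{1,s}_{\rm loc}$ for some $s>2$.

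They obtained $C^{1,\alpha}\cap W^{2,2}$ regularity, up to the boundary for smooth contours, under an additional hypothesis [HM2, HM3]. The integrand must have a *perfect dominance function*. This is a majorant $G(x,p)\ge F(x,p_1\times p_2)$ that is $2$-homogeneous and uniformly convex in $p$, is $C^2$ for $p\neq0$, and gives equality exactly at conformal $p$. They constructed one for integrands sufficiently close to the area [HM4]. Such functions do not always exist, as the example in §2 shows. To my knowledge, $C^1$ regularity and the absence of branch points have remained open for general elliptic $F$; see the discussion in [OM].

Related theories treat other classes of surfaces.

* For even $F$ and contours on the boundary of a convex set, White [W] constructed a smooth embedded minimising disc. De Rosa, Halavati and Wang [DHW] recently treated minimising sequences in isotopy classes, again for even $F$. For non-even integrands, embedded minimising discs can fail to exist [T].
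* Minimising currents are regular [SSA], but their topology is not prescribed.
* The anisotropic Allard theorem [DFT] applies at flat points of density one, so it does not cover branch points or self-intersections.

### New results

Let $F$ be any elliptic integrand.

**Theorem A.** *Let $X$ be a nonconstant conformal critical point on a connected open set $\Omega\subset\mathbb C$. On each $\Omega'\Subset\Omega$ we have $X\in C^{1,\alpha}\cap W^{2,s}$ for some $\alpha>0$ and $s>2$, and the unit normal is in $W^{1,s}$. Near each $w_0$,*
$$X_w=(w-w_0)^{m-1}A(w)$$
*with an integer $m\ge1$ and a Hölder continuous $A$ with $A(w_0)\ne0$. In particular, branch points are isolated. Away from them, $X\in W^{2,s}_{\rm loc}$ for all $s<\infty$, and $X$ is smooth if $F$ is.*

**Theorem B.** *For any Jordan curve $\Gamma$, every conformal minimiser is an immersion of $\mathbb D$.*

**Theorem C.** *If $\Gamma$ is a regular $C^2$ curve, every conformal minimiser is in $C^{1,\alpha}(\overline{\mathbb D})$ for some $\alpha>0$.*

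We do not treat higher codimension, boundary branch points, or second derivatives at the boundary.

### Method

Put $\xi=F_z$. Bao and Li [BL] write the anisotropic stress as $Z_k(n)\nabla X$, where
$$Z_k(n)=F(n)I-n\xi^T-\xi n^T+k\,nn^T.$$
The last term does not change the equation. For large $k$ it absorbs the errors involving normal components, however strong the anisotropy.

We put such a stabiliser into the test function. This gives a monotonicity inequality (Lemma 1) that replaces the convexity of a dominance function. The stabilising term is also the Jacobian of a quasiregular map. There is one such map for each direction in $S^2$, and the Borsuk–Ulam theorem then forces every blow-up to be planar.

We use standard elliptic theory [GT] and the lemmas of Morrey, Campanato and Gehring [Gi]. A planar map $f\in W^{1,2}_{\rm loc}$ is *$K$-quasiregular* if $|Df|^2\le K\det Df$. By Stoilow factorisation [AIM], it is a holomorphic function composed with a quasiconformal homeomorphism. We need three standard facts.

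* **(Q1)** If $f\not\equiv0$, its zeros are isolated. If also $f(0)=0$, then $\max_{B_{2r}}|f|\le C_f\max_{B_r}|f|$ for small $r$.
* **(Q2)** $\int_{B_r}|Df|^2\le C\max_{B_{2r}}|f|^2$.
* **(Q3)** On a domain, a locally uniform limit of zero-free $K$-quasiregular maps is zero-free or identically zero.

## 2. The stabilised monotonicity inequality

For matrices $p=(p_1,p_2)$ and $q=(q_1,q_2)$ with two columns, including row vectors, put
$$p\wedge q=p_1\cdot q_2-p_2\cdot q_1,\qquad p^\perp=(-p_2,p_1).$$
Then $p\wedge q^\perp$ is the Euclidean inner product of $p$ and $q$. Cross products act on columns.

Let $\mathcal K\subset\mathbb R^{3\times2}$ be the cone of conformal matrices. For $p\in\mathcal K\setminus\{0\}$, put $N=p_1\times p_2$ and $n=N/|N|$. For unit vectors $a$,
$$p\times n=p^\perp,\qquad |a^Tp|^2=|N|\,|n\times a|^2,\qquad |p|^2=2|N|.$$

Define $S(x,p)=p\times\xi(x,n)$ and $S(x,0)=0$. The Euler–Lagrange equation is
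$$\int D\varphi\wedge S(X,DX)+F_x(X,X_u\times X_v)\cdot\varphi=0. \tag{1}$$
It extends to compactly supported $\varphi\in W^{1,2}\cap L^\infty$. Conformal minimisers satisfy (1), because the varied integrand is of second order wherever $DX=0$. In the notation of [BL], $(S_2,-S_1)=Z_k(n)p$ for every $k$.

Throughout, constants are uniform for $x$ in a bounded set. The map $S(x,\cdot)$ is Lipschitz on $\mathcal K$, and $|S(x,p)-S(x',p)|\le C|x-x'||p|$.

Freeze $x$ and omit it. For $a\in S^2$, define
$$b_a=\tfrac12\big(\xi(a)+\xi(-a)\big),\qquad e_a=\tfrac12\big(\xi(a)-\xi(-a)\big),\qquad h=a\cdot e_a>0,$$
$$T_a(p)=S(p)-p\times b_a,\qquad P_a=I-aa^T,\qquad M_a=P_a+k\,ae_a^T .$$

**Lemma 1.** *There are $c,C,k>0$ such that the following hold for all $a\in S^2$ and $p\in\mathcal K$.*

(i) $(a^Tp)\wedge(e_a^TT_a(p))\ge c|a^Tp|^2$ *and* $|e_a^TT_a(p)|\le C|a^Tp|$.

(ii) $|P_aT_a(p)-hp^\perp|\le C|a^Tp|$.

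(iii) *If $q\in\mathbb R^{3\times2}$ satisfies $a^Tq=0$, then $R=M_aT_a(p)-hq^\perp$ satisfies*
$$(p-q)\wedge R\ge c|p-q|^2,\qquad |R|\le C|p-q| .$$

The matrix $q$ need not be conformal, and every $q$ admits such an $a$.

*Proof.* The case $p=0$ is immediate. Otherwise put $e=e_a$ and $\eta=\xi(n)-b_a$, so that $T_a(p)=p\times\eta$. By ellipticity, the Weierstrass excess of two unit vectors satisfies
$$E(n,n'):=F(n)-\xi(n')\cdot n\ge c|n-n'|^2.$$
Directly from the definitions,
$$h\mp a\cdot\eta=E(\pm a,n),\qquad \eta\cdot n\mp e\cdot n=E(n,\pm a).$$
Since $e\cdot(p_j\times\eta)=p_j\cdot(\eta\times e)$, we obtain
$$\begin{aligned}(a^Tp)\wedge(e^TT_a(p))&=\big(a\times(\eta\times e)\big)\cdot N\\
&=|N|\big[h\,\eta\cdot n-(a\cdot\eta)(e\cdot n)\big]\\
&=\tfrac12|N|\big[E(a,n)E(n,-a)+E(-a,n)E(n,a)\big].\end{aligned}$$
As $|n-a|^2|n+a|^2=4|n\times a|^2$, the first part of (i) follows.

Choose $\sigma=\pm1$ with $\sigma a\cdot n\ge0$. Then
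$$|n-\sigma a|+|\eta-\sigma e|\le C|n\times a|.$$
Hence $|\eta\times e|$, $|P_a-P_n|$ and $|\eta\cdot n-h|$ are all at most $C|n\times a|$. The first bound completes (i). The other two give (ii), because $P_n(p\times\eta)=(\eta\cdot n)p^\perp$.

For (iii), use $a^T(p-q)=a^Tp$. By (i) and (ii),
$$(p-q)\wedge R\ge h|p-q|^2-C|p-q||a^Tp|+kc|a^Tp|^2 .$$
For large $k$ this is at least $\frac h2|p-q|^2$. The bound on $|R|$ also follows from (i) and (ii). ∎

For even $F$, the bracket in this proof is $F(a)F(n)-(a\cdot\xi(n))(n\cdot\xi(a))$. De Philippis, De Rosa and Ghiraldin used its positivity to verify their atomic condition [DDG].

**Example.** Monotonicity fails without stabilisation. Let $F(z)$ be even in each coordinate, with $F(\mathbf e_3)=1$ and $F(\mathbf e_2)=16$. For $p=(\mathbf e_1,\mathbf e_2)$ and $q=\frac14(\mathbf e_1,\mathbf e_3)$ we have $S(p)=p^\perp$ and $S(q)=16q^\perp$. Therefore
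$$(p-q)\wedge(S(p)-S(q))=2-\tfrac{17}4+2<0 .$$
A perfect dominance function would be convex and would have gradient $(S_2,-S_1)$ at $p$ and $q$. So none exists for such an $F$.

## 3. Blow-ups are planar

Let $X$ be a bounded conformal critical point.

**Lemma 2.** *Let $B_{2r}\subset\Omega$, let $\ell$ be affine, and put $V=X-\ell$ and $\omega=\operatorname{osc}_{B_{2r}}X$. Then*
$$\int_{B_r}|DX-D\ell|^2\le\frac C{r^2}\int_{B_{2r}\setminus B_r}|V|^2+C\Big(\omega+\sup_{B_{2r}}|V|\Big)\int_{B_{2r}}|DX|^2. \tag{2}$$
*If $F$ is independent of $x$, the last term is absent, and $X$ need not be assumed continuous or bounded.*

*Proof.* Freeze $x$ at the value of $X$ at the centre. Put $q=D\ell$ and choose $a$ with $a^Tq=0$. Test (1) with $\vartheta^2M_a^TV$, where $\vartheta$ is a standard cutoff between $B_r$ and $B_{2r}$.

Both $M_a(DX\times b_a)$ and $hq^\perp$ are gradients. Their wedge products with $D(\vartheta^2V)$ therefore integrate to zero. With $R$ as in Lemma 1 for $p=DX$, this gives
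$$\int D(\vartheta^2V)\wedge R\le C\omega\int|D(\vartheta^2V)||DX|+C\int\vartheta^2|V||DX|^2 .$$
Now apply Lemma 1(iii) and Young's inequality. ∎

Write
$$\Phi(y,r)=\frac1{|B_r|}\int_{B_r(y)}|DX|^2,\qquad \Psi(y,r)=\min_q\frac1{|B_r|}\int_{B_r(y)}|DX-q|^2 .$$
Take $\ell$ in (2) to be the mean of $X$ on the annulus. When $\omega$ is small, Poincaré's inequality and hole filling give $\int_{B_r}|DX|^2\le\theta\int_{B_{2r}}|DX|^2$ with a fixed $\theta<1$. After shrinking $\Omega$, Morrey's lemma gives $\beta\in(0,1)$ with
$$\operatorname{osc}_{B_r(y)}X+r\,\Phi(y,r)^{1/2}\le Cr^\beta\qquad\text{for all }B_r(y)\subset\Omega. \tag{3}$$
If $F$ is independent of $x$, this argument bounds the scale-invariant $C^{0,\beta}$ seminorm of $X$ on $B_r$ by $C\|DX\|_{L^2(B_{2r})}$. The same bound holds for any $Y$ with $|DY|\le C|DX|$.

A *rescaling at $(y,r)$* is a map
$$w\mapsto \frac{X(y+rw)-\text{const}}{r\,\Phi(y,r)^{1/2}} .$$

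**Lemma 3.** *Let $r_j\to0$ and $X(y_j)\to x_\infty$. Suppose that rescalings $X_j$ at $(y_j,r_j)$ are bounded in $W^{1,2}(B_L)$. Then a subsequence converges strongly in $W^{1,2}_{\rm loc}(B_L)$ to a conformal critical point of $F(x_\infty,\cdot)$.*

*Proof.* Pass to a limit $X_\infty$, weakly in $W^{1,2}$ and strongly in $L^2$. For a fixed affine $\ell$, the last term of (2), rescaled to $X_j-\ell$, tends to zero by (3). On a disc $B_{2\rho}\subset B_L$, let $\ell$ have the same mean and mean gradient as $X_\infty$. Then
$$\limsup_j\int_{B_\rho}|DX_j-DX_\infty|^2\le C\min_q\int_{B_{2\rho}}|DX_\infty-q|^2 .$$
Cover a compact set by discs $B_\rho$ whose doubles have bounded overlap. The sum of the right sides tends to zero as $\rho\to0$. So the convergence is strong, and conformality and (1) pass to the limit. The limit is continuous by the remark after (3). ∎

**Proposition 4.** *Let $F$ be independent of $x$, and let $X$ be a nonconstant conformal critical point on $B_1$. As $r\to0$, either $\Phi(0,r)\to0$ or $\Psi(0,r)/\Phi(0,r)\to0$.*

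*Proof.* By (1), $S(DX)=DY$ for some Hölder continuous $Y$. Normalise $X(0)=Y(0)=0$ and put
$$f_a=a\cdot X+i\,e_a\cdot(Y-X\times b_a),\qquad a\in S^2 .$$
By Lemma 1(i), all the $f_a$ are $K$-quasiregular with the same $K$.

Let $I(r)=\int_{B_r}|DX|^2$ and $\sigma(r)=\sum_i\max_{B_r}|f_{a_i}|$, where $(a_i)$ is an orthonormal basis. By (Q2) and the Hölder bound,
$$I(r)\le C\sigma(2r)^2,\qquad \sigma(r)^2\le CI(2r).$$
So (Q1) gives $0<I(2r)\le CI(r)$ for small $r$.

Given $r_j\to0$, rescale $X$ and $Y$ by the same factor, keeping their values at $0$ equal to zero. A subsequence converges locally uniformly and in $W^{1,2}_{\rm loc}(\mathbb C)$ to a nonconstant pair $(X_\infty,Y_\infty)$ of polynomial growth. Let $f_a^\infty$ be the corresponding maps. By (Q1) and (Q3),
$$\text{each }f_a^\infty\text{ is identically zero or has no zero in }\mathbb C\setminus\{0\}. \tag{4}$$

Since $b_{-a}=b_a$ and $e_{-a}=-e_a$, the continuous map $S^2\to\mathbb C$, $a\mapsto f_a^\infty(1)$, is odd. By the Borsuk–Ulam theorem it vanishes at some $a$. Then (4) gives $a\cdot X_\infty\equiv0$.

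By Lemma 1(ii),
$$h\,(DX_\infty)^\perp=D\big(P_a(Y_\infty-X_\infty\times b_a)\big),$$
so $X_\infty$ is harmonic. It is also planar, conformal and of polynomial growth. Hence $X_\infty=\operatorname{Re}(Ag)$, where $A\in\mathbb C^3\setminus\{0\}$, $A\cdot A=0$, and $g$ is a polynomial with $g(0)=0$.

The normal $n$ of $X_\infty$ is constant, so $Y_\infty=X_\infty\times\xi(n)$. For $a'\perp a$, the map $f^\infty_{a'}$ is not identically zero, and it vanishes wherever $g$ does. By (4), $g=cw^m$ with $m\ge1$.

Thus every limit point of $I(r/2)/I(r)$ as $r\to0$ has the form $4^{-m}$. This ratio is continuous in $r$, so $m$ does not depend on the sequence. If $m\ge2$, then $\Phi(0,r/2)/\Phi(0,r)\to4^{1-m}<1$, and so $\Phi\to0$. If $m=1$, every blow-up is linear, and so $\Psi/\Phi\to0$. ∎

## 4. Hölder continuity of the gradient

We return to general $F$ and assume (3). When $\Phi(y,r)>0$, put
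$$\Theta(y,r)=\frac{\Psi(y,r)}{\Phi(y,r)}+r^{\beta/2}.$$
The next lemma follows the usual blow-up scheme of partial regularity theory [E].

**Lemma 5.** *There are $\tau\in(0,\frac14)$ and $\varepsilon>0$ such that $\Theta(y,r)\le\varepsilon$ implies $\Phi(y,\tau r)>0$ and $\Theta(y,\tau r)\le\frac12\Theta(y,r)$.*

*Proof.* Fix $\tau$, to be chosen below. Suppose there are counterexamples with $\delta_j^2=\Theta(y_j,r_j)\to0$. Note that $r_j^\beta\le\delta_j^4$.

Let $X_j$ be the rescalings with mean zero on $B_1$. Since $DX_j\in\mathcal K$ a.e., there is $q_j\in\mathcal K$ within $\delta_j$ of the mean of $DX_j$. Then $V_j=(X_j-q_jw)/\delta_j$ is bounded in $W^{1,2}(B_1)$ by a universal constant. Pass to a subsequence with
$$V_j\rightharpoonup V,\qquad x_j=X(y_j)\to x_\infty,\qquad q_j\to q=\lambda(t_1,t_2).$$
Here $t_1,t_2$ are orthonormal and $\lambda=2^{-1/2}$. Put $a=t_1\times t_2$, and let $V^1,V^2,V^3$ be the components of $V$ in the frame $(t_1,t_2,a)$.

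Both $q_j$ and $q_j+\delta_jDV_j$ are conformal. Divide the conformality relations by $\delta_j$ and pass to the limit. This shows that $V^1+iV^2$ is holomorphic.

The formula for $S$ defines a $C^1$ map on a full neighbourhood of $(x_\infty,q)$. The difference
$$\delta_j^{-1}\big(S(x_j,DX_j)-S(x_j,q_j)\big)-S_p(x_\infty,q)DV_j$$
is bounded by $C|DV_j|$ and tends to zero in measure, hence in $L^1$. By (3), the $x$-dependence contributes $O(r_j^\beta)=o(\delta_j)$ to the rescaled equation (1). Therefore
$$\int D\varphi\wedge S_p(x_\infty,q)DV=0\qquad\text{for all }\varphi\in C_c^\infty(B_1).$$

Let $H$ be the matrix of $F_{zz}(x_\infty,a)$ on $a^\perp$. The variation of the normal in the direction $DV$ is $\dot n=-\lambda^{-1}(V^3_ut_1+V^3_vt_2)$. Consequently
$$\xi(a)^TS_p\,DV=\xi(a)^T(q\times H\dot n)=F(a)\,(H\nabla V^3)^\perp .$$
Taking $\varphi$ parallel to $\xi(a)$ gives $\operatorname{div}(H\nabla V^3)=0$.

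By interior estimates, the first-order Taylor polynomial $\ell$ of $V$ at $0$ satisfies $|V-\ell|\le C|w|^2$ on $B_{1/2}$. By (2) and (3),
$$\int_{B_\tau}|DV_j-D\ell|^2\le\frac C{\tau^2}\int_{B_{2\tau}}|V_j-\ell|^2+\frac{Cr_j^\beta}{\delta_j^2}\le C\tau^4+o(1).$$
Also $\Phi(y_j,\tau r_j)/\Phi(y_j,r_j)\to1$. Hence
$$\limsup_j\delta_j^{-2}\,\Theta(y_j,\tau r_j)\le C\tau^2+\tau^{\beta/2},$$
with $C$ independent of $\tau$. Choosing $\tau$ so that this is below $\frac12$ gives a contradiction. ∎

**Lemma 6.** *There are $\theta_0\in(0,\tau]$ and $r_0>0$ with the following property. For $r\le r_0$ and $B_r(y)\subset\Omega$, some $\theta\in[\theta_0,\frac12]$ satisfies*
$$\Phi(y,\theta r)\le\tfrac12\Phi(y,r)\qquad\text{or}\qquad\Theta(y,\theta r)\le\varepsilon .$$

*Proof.* Otherwise take counterexamples with $\theta_0,r_0\to0$. Lemma 3 gives a conformal critical point of a frozen integrand with $\Phi(0,\theta)\ge\frac12$ and $\Psi(0,\theta)\ge\varepsilon\Phi(0,\theta)$ for all $\theta\le\frac12$. This contradicts Proposition 4. ∎

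**Proposition 7.** *There is $\alpha>0$ such that, for $\rho\le r\le r_0$ and $B_r(y)\subset\Omega$,*
$$\Psi(y,\rho)\le C(\rho/r)^{2\alpha}\big(\Psi(y,r)+r^{\beta/2}\Phi(y,r)\big). \tag{5}$$
*Hence $X\in C^{1,\alpha}_{\rm loc}(\Omega)$, by Campanato's lemma.*

*Proof.* Define $\alpha$ by $\theta_0^{2\alpha}=\frac12$, and omit $y$. It suffices to prove (5) along a sequence of radii tending to zero with bounded consecutive ratios. We may assume $\Phi(r)>0$.

Suppose first that $\Theta(r)\le\varepsilon$. By Lemma 5, $\Theta(\tau^ir)\le2^{-i}\Theta(r)$. The triangle inequality gives
$$\Phi(\tau\rho)^{1/2}\le\big(1+\tau^{-1}\Theta(\rho)^{1/2}\big)\Phi(\rho)^{1/2}.$$
So $\Phi(\tau^ir)\le C\Phi(r)$ and $\Psi(\tau^ir)\le C2^{-i}\Theta(r)\Phi(r)$. This gives (5).

If $\Theta(r)>\varepsilon$, it suffices to show $\Psi(\rho)\le C(\rho/r)^{2\alpha}\Phi(r)$. Apply Lemma 6 repeatedly. While its first alternative holds, the successive radii $\rho_i$ satisfy
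$$\Psi(\rho_i)\le\Phi(\rho_i)\le2^{-i}\Phi(r)\le(\rho_i/r)^{2\alpha}\Phi(r).$$
If the second alternative first occurs at radius $r'$, then $\Phi(r')\le C(r'/r)^{2\alpha}\Phi(r)$. The first case then applies below $r'$. ∎

## 5. Proof of Theorem A

**The immersed part.** Let $\Omega_0=\{DX\ne0\}$. Near a point of $\Omega_0$, after a rotation, $X$ is a $C^1$ diffeomorphism onto a graph $x_3=g(x')$. By (1), $g$ is a weak solution of the Euler–Lagrange equation of
$$\int\Lambda(x',g,\nabla g)\,dx',\qquad\Lambda(x',x_3,p)=F\big((x',x_3),(-p,1)\big). \tag{6}$$
Here $\Lambda\in C^2$ and $\Lambda_{pp}>0$. Difference quotients give $g\in W^{2,2}_{\rm loc}$. The $L^s$ theory for continuous coefficients then gives $g\in W^{2,s}_{\rm loc}$ for all $s<\infty$. Thus $n\in W^{1,s}_{\rm loc}(\Omega_0)$.

From $X_u=X_v\times n$ and $X_v=-X_u\times n$ we get
$$\Delta X=X_v\times n_u-X_u\times n_v. \tag{7}$$
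So $X\in W^{2,s}_{\rm loc}(\Omega_0)$. If $F$ is smooth, then $g$ is smooth, and so is the conformal parametrisation $X$ of its graph.

**Finite total curvature.** Work in a connected $\Omega'\Subset\Omega$ on which $X$ is nonconstant. On $\Omega_0$ put $\lambda=|X_u|$, $t_i=\partial_iX/\lambda$ and $B_{ij}=t_i\cdot\partial_jn$. The matrix $B$ is symmetric, $|B|=|Dn|$, and $\det B=n\cdot(n_u\times n_v)$.

Equation (1) reads $X_v\times\partial_u\xi-X_u\times\partial_v\xi=F_x$. Its normal component gives $|\operatorname{tr}(HB)|\le C\lambda$, where $H$ is $F_{zz}(X,n)$ in the frame $(t_1,t_2)$. Square this inequality in an eigenbasis of $B$. Since $\lambda$ is bounded,
$$c|Dn|^2\le-\,n\cdot(n_u\times n_v)+C. \tag{8}$$

Conformality gives $t_2\cdot\partial_vt_1=\partial_u\log\lambda$ and $t_2\cdot\partial_ut_1=-\partial_v\log\lambda$. So the Gauss equation $\Delta\log\lambda=-\det B$ holds weakly. Hence
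$$\Delta(\log\lambda+C|w|^2)\ge c|Dn|^2\quad\text{on }\Omega_0\cap\Omega'.$$
The function $\log\lambda+C|w|^2$ is continuous with values in $[-\infty,\infty)$, and equals $-\infty$ off $\Omega_0$. It is therefore subharmonic on all of $\Omega'$, and it is not identically $-\infty$.

It follows that $\{\lambda=0\}$ is a closed polar set, and so has zero length. The Riesz measure is locally finite, so $|Dn|^2$ is locally integrable across this set. Thus $n\in W^{1,2}_{\rm loc}(\Omega')$, and (7) and (8) hold on $\Omega'$.

**Higher integrability.** If $\int_{B_{2r}}|Dn|^2\le1$, then for a.e. $\rho\in(r,2r)$,
$$\Big|\int_{B_\rho}n\cdot(n_u\times n_v)\Big|\le C\Big(\int_{\partial B_\rho}|Dn|\Big)^2. \tag{9}$$
To see this, we may assume that $n$ is smooth, by the density of smooth maps in $W^{1,2}(B_{2r},S^2)$ [SU]. The image has area at most $1$, counted with multiplicity. So (9) is clear if the boundary curve has length at least $1$. Otherwise the curve lies in a cap of radius $\frac12$, and the image omits a point of the opposite hemisphere. The area form is exact away from that point, and Stokes' theorem gives (9).

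Combining (8) and (9) for a suitable $\rho$ gives
$$\frac1{r^2}\int_{B_r}|Dn|^2\le C\Big(\frac1{r^2}\int_{B_{2r}}|Dn|\Big)^2+C .$$
By Gehring's lemma, $Dn\in L^s_{\rm loc}$ for some $s>2$. Then (7) gives $X\in W^{2,s}_{\rm loc}$ and $|\partial_{\bar w}X_w|\le C|Dn||X_w|$.

By the Carleman similarity principle [MS, §2.3], $X_w$ is locally an invertible $W^{1,s}$ matrix times a holomorphic vector. That vector is not identically zero, so the stated expansion follows. ∎

## 6. Proof of Theorem B

We adapt Osserman's surgery [O] and the quotient construction of Gulliver, Osserman and Royden [GOR].

The difference $d$ of two Lipschitz solutions for (6) satisfies
$$\int A\nabla d\cdot\nabla\psi+b\cdot\nabla(d\psi)+c\,d\psi=0\qquad(\psi\in C_c^\infty). \tag{10}$$
The coefficients are averages of second derivatives of $\Lambda$. They are bounded, and $A$ is symmetric and uniformly elliptic. The next lemma is a form of the classical Bers–Nirenberg representation.

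**Lemma 8.** *Let $d$ be a Lipschitz solution of such an equation, with $d(0)=0$. Near $0$, either $d\equiv0$ or $d=\varrho\operatorname{Re}\chi^l$, where $\varrho>0$, $l\ge1$, and $\chi$ is quasiconformal with $\chi(0)=0$. If $A$ tends to a multiple of $I$ at $0$, the dilatation of $\chi$ can be taken to tend to $1$ there.*

In particular, a solution on a domain that vanishes on a nonempty open set vanishes identically.

*Proof.* On a small disc the form in (10) is coercive. The solution $\varrho$ with boundary value $1$ is continuous, and it tends uniformly to $1$ as the disc shrinks [GT, Ch. 8]. So we may assume $\varrho>0$.

Test the equation for $d$ with $\varrho\psi$, test that for $\varrho$ with $d\psi$, and subtract. This gives $\operatorname{div}(\varrho^2A\nabla v)=0$ for $v=d/\varrho$. Define $v^*$ by $\nabla v^*=(\varrho^2A\nabla v)^\perp$. Then $v+iv^*$ is quasiregular. Normalise $v^*(0)=0$ and apply Stoilow factorisation. For the last assertion, scale $\varrho$ so that $\varrho^2A\to I$ at $0$. ∎

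Let $X$ be a conformal minimiser.

**Step 1: near each point the image is a single graph.** Let $w_0$ be a branch point, with $m\ge2$ as in Theorem A. Choose oriented affine coordinates $(z,x_3)\in\mathbb C\times\mathbb R$ in which $X(w_0)=0$, the oriented limiting tangent plane is $\mathbb C\times\{0\}$, and $\Lambda_{pp}(0,0,0)$ is a multiple of $I$.

Since $n$ is continuous, $z\circ X$ is quasiregular near $w_0$. So there is a quasiconformal coordinate $\zeta$ in which
$$X=(\zeta^m,g(\zeta))$$
near a closed disc $\Delta$ centred at $0$. Away from $0$, the branches of $g$, viewed as functions of $z$, are solutions for (6). Their gradients tend to zero at $0$.

Put $\mu=e^{2\pi i/m}$ and $d(\zeta)=g(\mu\zeta)-g(\zeta)$. The conformal change from $z$ to $\zeta$ conjugates $A$ by rotations and keeps $b$ and $c$ bounded. So $d$ satisfies (10) in $\zeta$, with $A$ tending to a multiple of $I$ at $0$. The point $0$ is removable because $d$ is Lipschitz.

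Suppose $d\not\equiv0$ near $0$, and write $d=\varrho\operatorname{Re}\chi^l$. The dilatation of $\chi$ tends to $1$. By compactness of normalised quasiconformal maps, $\chi(r\zeta)/\chi(r)\to\zeta$ locally uniformly as $r\to0$. Hence $\chi(\mu\zeta)/\chi(\zeta)\to\mu$ as $\zeta\to0$.

Let $\gamma$ be the preimage under $\chi$ of a short segment from $0$ on which $\operatorname{Re}(\cdot)^l$ vanishes. Then $\gamma$ has measure zero, and $d$ vanishes on $\gamma$ and changes sign across it. Moreover $\gamma\cap\mu\gamma=\{0\}$, since $\chi(\mu\zeta)/\chi(\zeta)$ is not a positive real number for small $\zeta$.

Cut $\Delta$ along the arc $\gamma\cup\mu\gamma$, with both halves oriented away from $0$. Using $\zeta\mapsto\mu\zeta$, glue the left bank of $\gamma$ to the right bank of $\mu\gamma$, and the right bank of $\gamma$ to the left bank of $\mu\gamma$. Each gluing folds together two adjacent edges of the slit. The result $\Sigma$ is therefore a disc.

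Both $z$ and $g$ descend continuously to $\Sigma$. The map $z$ has finite fibres and is an orientation-preserving local homeomorphism away from three points. So $\Sigma$ has a complex structure in which $z$ is holomorphic. Near an interior point of a seam, the new height $\tilde g$ is the maximum or the minimum of $g(\zeta)$ and $g(\mu\zeta)$. Hence $(z,\tilde g)$ is Lipschitz on $\Sigma$.

Parametrise $\Sigma$ by a diffeomorphism from $\Delta$ that is the identity on the boundary, and substitute this piece into $X$. We obtain a map in $\mathcal C(\Gamma)$ with the same value of $\mathcal F$, hence a minimiser. So $\tilde g$ is a Lipschitz weak solution for (6) near a seam point. But $\tilde g-g$ vanishes on one side of $\gamma$ and not on the other. This contradicts Lemma 8.

Thus $g$ is a function of $z$ near $0$. Its gradient is Hölder continuous by Theorem A, and it solves the equation across $0$.

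**Step 2: $X$ is injective on $\partial\mathbb D$.** Otherwise $X$ is constant on a boundary arc. Extend it by that constant across the arc to a larger Jordan domain, and compose with a Riemann map. The result is a conformal minimiser that is constant on an open set. This contradicts Theorem A.

**Step 3: factorisation.** By Step 1, each $w\in\mathbb D$ determines a germ $\pi(w)$ of an oriented embedded surface at $X(w)$. Give the set $\mathcal M$ of these germs its natural topology.

The space $\mathcal M$ is Hausdorff. Indeed, two inseparable germs have the same base point and oriented tangent plane. They are graphs of solutions that agree on an open set, so they coincide by Lemma 8.

Isothermal coordinates make $\mathcal M$ a Riemann surface, and $\pi$ is holomorphic. Lift $\pi$ to the universal cover of $\mathcal M$, viewed as a subset of $\widehat{\mathbb C}$. We obtain
$$X=\iota\circ f,$$
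where $f:\mathbb D\to\widehat{\mathbb C}$ is holomorphic, $W=f(\mathbb D)$, and $\iota:W\to\mathbb R^3$ is a conformal $C^1$ immersion. It remains to prove that $f$ is injective.

**Step 4: $f$ is injective.** Let $U$ be the set of $y\in\partial\mathbb D$ at which $f$ has a cluster value $p\in W$. For such $y$ and $p$, take a closed disc $Q\subset W$ about $p$ on which $\iota$ is injective. Then $X(y)=\iota(p)\notin\iota(\partial Q)$. For small $\delta$, the connected set $f(\mathbb D\cap B_\delta(y))$ therefore lies in $Q$, and $f=(\iota|_Q)^{-1}\circ X$ there.

Hence $U$ is open, and $f$ extends to a continuous proper map $\mathbb D\cup U\to W$. By Step 2, it is injective on $U$. We rule out two cases.

*Case 1: $U\neq\emptyset$ and $\partial\mathbb D\setminus U$ has at least two points.* Let $\{e^{it}:t\in J\}$ be a component of $U$, so that $|J|<2\pi$. Since $W=f(\mathbb D)$, the path $t\mapsto f(e^{it})$ has a maximal lift $c:(t_-,t_+)\to\mathbb D$ under $f$, with $(t_-,t_+)\subset J$.

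The lift approaches $\partial\mathbb D$ at both ends. This follows from maximality if $t_\pm\in J$, and from properness otherwise. Since $X(c(t))=X(e^{it})$, Step 2 shows that $c$ is injective and that $c(t)\to e^{it_\pm}$.

The crosscut $c$, followed by the boundary arc from $e^{it_+}$ to $e^{i(t_-+2\pi)}$, is the positively oriented boundary of a proper Jordan subdomain of $\mathbb D$. The restriction of $X$ to this subdomain spans $\Gamma$ with strictly smaller $\mathcal F$. After composing with a Riemann map, this contradicts minimality.

*Case 2: $\partial\mathbb D\setminus U$ has at most one point.* If $U=\partial\mathbb D$, then $W$ is compact and open, so $W=\widehat{\mathbb C}$.

If $\partial\mathbb D\setminus U=\{y\}$, then $\partial W$ is the cluster set of $f$ at $y$, which is nonempty and connected. So $W$ is simply connected, and its one-point compactification $W\cup\{*\}$ is a sphere. Setting $f(y)=*$ and $\iota(*)=X(y)$ extends both maps continuously.

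In either situation, $f(\partial\mathbb D)$ is an oriented Jordan curve in a sphere. Let $G\subset W$ be the component on its left, and let $\psi:\mathbb D\to G$ be a Riemann map. By Carathéodory's theorem for free boundary arcs, $\psi^{-1}$ extends homeomorphically to $f(U)$, mapping it onto an open arc or onto the whole circle. At any remaining boundary points, $\psi$ tends to $*$. Hence $\iota\circ\psi\in\mathcal C(\Gamma)$.

The map $f$ covers all of $W$, and $W\setminus G$ has nonempty interior. So $\mathcal F(\iota\circ\psi)<\mathcal F(X)$, again a contradiction.

Therefore $U=\emptyset$, and $f:\mathbb D\to W$ is proper, of some finite degree $\nu$. List the fibre through $w$ as $w_1,\dots,w_\nu$, with multiplicity. As $w\to y\in\partial\mathbb D$, each $w_i$ approaches $\partial\mathbb D$ and $X(w_i)\to X(y)$. So $w_i\to y$ by Step 2.

If $\nu\ge2$, the holomorphic function $w\mapsto\prod_{i\ne j}(w_i-w_j)$ tends to zero on $\partial\mathbb D$, and so vanishes identically. This is impossible, since generic fibres are simple. Hence $\nu=1$, and $X=\iota\circ f$ is an immersion. ∎

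## 7. Proof of Theorem C

Let $\mathbf t$ be a compactly supported $C^1$ vector field on $\mathbb R^3$ that equals the unit tangent on $\Gamma$.

**Tangential variations.** Equation (1) holds for every $\varphi\in W^{1,2}\cap C^0(\overline{\mathbb D})$ that is parallel to $\mathbf t(X)$ on $\partial\mathbb D$. It suffices to check this for $\varphi=\psi\,\mathbf t(X)$.

Let $X_\epsilon(w)$ be the image of $X(w)$ under the flow of $\mathbf t$ for time $\epsilon\psi(w)$. Its trace has the form $\gamma(\theta+g(\theta))$, where $\gamma$ is a regular $2\pi$-periodic parametrisation of $\Gamma$ and $g\in C^0\cap H^{1/2}$. Extend $g$ in $C^0\cap W^{1,2}$ to $1\le|w|\le2$, with value zero on $|w|=2$. Attaching the map $\gamma(\theta+g)$ adds no area and gives monotone boundary values. So $\mathcal F(X_\epsilon)\ge\mathcal F(X)$, and we differentiate at $\epsilon=0$.

**The boundary form of (2).** By a Möbius transformation, work locally in the upper half-plane. Fix $y\in\mathbb R$ and a small half-disc $B^+$ centred at $y$. Put $x_0=X(y)$, $t=\mathbf t(x_0)$ and $\omega=\operatorname{osc}_{B^+}X$.

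Near $x_0$, write $\Gamma$ as $x_0+st+\kappa(s)$, with $\kappa\perp t$ and $\kappa(0)=\kappa'(0)=0$. Then
$$X'=X-x_0-\kappa\big(t\cdot(X-x_0)\big)$$
is parallel to $t$ on $\mathbb R$, and $|DX'-DX|\le C\omega|DX|$.

Call a matrix $q$ *adapted* if $q_1\parallel t$ and $q_2\perp t$. Call an affine map $\ell$ adapted if $D\ell$ is adapted and $\ell(\mathbb R)\subset\mathbb Rt$. For such an $\ell$, put $q=D\ell$ and $V=X'-\ell$, and choose $a\perp t$ with $a^Tq=0$. On $\mathbb R$ we have $M_a^TV=V$. Hence
$$\varphi=\vartheta^2\big(M_a^TV+(t\cdot V)(\mathbf t(X)-t)\big)$$
is an admissible test function.

On $\mathbb R$, the vector $M_a^TV$ is parallel to $t$, while $X'\times b_a$ and $q^\perp w$ are orthogonal to $t$. So the two Jacobian integrals in the proof of Lemma 2 still vanish, with $X'$ in place of $X$. The additional errors are bounded by
$$C\omega|DX|\big(|D(\vartheta^2V)|+\vartheta^2|DX-q|\big)+C\vartheta^2|V||DX|^2 .$$
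Thus (2) holds on half-discs in $B^+$, for adapted $\ell$ and $V=X'-\ell$. Hole filling with constant $\ell\in\mathbb Rt$, together with its interior version, gives (3) uniformly up to the boundary.

**Decay at boundary points.** Define $\Phi^+$ and $\Psi^+$ on half-discs, minimising only over adapted $q$ in $\Psi^+$. Rescale $X'$, subtracting only multiples of $t$. Its rescaled gradient differs from that of $X$ by $O(r^\beta)$ in $L^2$. The arguments of §§3–4 need the following three changes.

1. *Lemma 3.* Strong convergence in the open half-disc is already proved. For half-discs centred on the diameter, (2) with constant $\ell$ gives
$$\limsup_j\int_{B_\rho^+}|DX_j|^2\le C\int_{B^+_{2\rho}}|DX_\infty|^2.$$
Summing shows that no energy concentrates along the diameter. The limit is parallel to the limiting tangent $t$ on $\mathbb R$. It satisfies the frozen equation for test functions parallel to $t$ there.

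2. *Proposition 4.* Use only directions $a\perp t$. Then $\operatorname{Re}f_a=0$ on $\mathbb R$, so $f_a$ extends quasiregularly by reflection. For an orthonormal basis $a_1,a_2$ of $t^\perp$, conformality gives $|DX|^2\le2\sum_i|a_i^TDX|^2$. So doubling follows as before.

   The odd real function $a\mapsto\operatorname{Im}f_a^\infty(1)$ has a zero on the circle $S^2\cap t^\perp$. Hence $X_\infty=t\operatorname{Re}g+t'\operatorname{Im}g$, with a unit vector $t'\perp t$ and a holomorphic $g$ that is real on $\mathbb R$. By reflection, $g$ is a polynomial. Applying (4) to $f^\infty_{t'}$ gives $g=cw^m$ with $c$ real. When $m=1$, $DX_\infty$ is adapted.

3. *Lemma 5.* The optimal adapted matrix has orthogonal columns whose lengths differ by $O(\delta_j)$. Rescaling one column gives a $q_j$ that is both adapted and conformal.

   The limit $V$ satisfies the same equations as before, with $V^2=V^3=0$ on $\mathbb R$. It is therefore smooth up to the diameter, with uniform estimates. Its Taylor polynomial is adapted, because $V^1_v=-V^2_u=0$ on $\mathbb R$. Approximate it by affine maps adapted to the tangents at $X(y_j)$, and apply (2).

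With these changes, the proofs of Lemma 6 and Proposition 7 apply unchanged. They give $\Psi^+(y,r)\le Cr^{2\alpha}$ at boundary points. Summing over dyadic radii gives $\Phi^+(y,r)\le C$. Decrease $\alpha$ so that $\alpha\le\beta/4$ and (5) also holds with this exponent.

Finally, let $y=y_1+id$ with $d>0$ small. For $\rho\ge d$, the mean square oscillation of $DX$ on the part of $B_\rho(y)$ in the half-plane is at most $C\Psi^+(y_1,2\rho)\le C\rho^{2\alpha}$. For $\rho<d$, estimate (5) with $r=d$ gives
$$\Psi(y,\rho)\le C(\rho/d)^{2\alpha}\big(d^{2\alpha}+d^{\beta/2}\big)\le C\rho^{2\alpha}.$$
Campanato's lemma and Theorem A now give $X\in C^{1,\alpha}(\overline{\mathbb D})$. ∎
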